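\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\mathbf{n}}
\newcommand{\conv}{\operatorname{conv}}

\title{Sharp regularity of optimal convex shapes\\ (Dirichlet case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in every dimension, a convex set minimizing a Dirichlet eigenvalue plus a multiple of the volume has a normal with modulus of continuity $1/\log(1/r)$. For $n\geqslant3$ this modulus is attained on the free boundary of the minimizers of the first eigenvalue in a $C^\infty$ box. Hence $C^{1,\alpha}$ regularity fails for every $\alpha>0$.
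\end{abstract}

\section{Introduction}

A convexity constraint makes the existence of optimal shapes easy to prove and their regularity hard to study. Few perturbations are admissible, and the usual free boundary condition is lost wherever the boundary contains a segment.

The model problem is
\begin{equation}\label{model}
\min\{\lambda_k(K)+\Lambda|K|:\ K\subset D,\ K\ \text{open, bounded and convex}\},
\end{equation}
where $\lambda_k$ is the $k$-th eigenvalue of the Dirichlet Laplacian, $\Lambda>0$, and the box $D$ is an open subset of $\R^n$. For $D=\R^n$ it is equivalent, by scaling, to minimizing $\lambda_k$ among convex sets of given volume. The basic regularity result is due to D.~Bucur \cite{B03}:
\vspace{0.1cm}

\noindent\textit{The minimizers of \eqref{model} have a boundary of class $C^1$.}
\vspace{0.1cm}

Without the convexity constraint much more is known. The methods of H.W.~Alt and L.A.~Caffarelli \cite{AC81} give smoothness of the free boundary outside a small singular set; see \cite{BL09} for $k=1$ and \cite{KL19} for higher eigenvalues.

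With the constraint, the planar problem for $\lambda_2$ has received the most attention. A.~Henrot and E.~Oudet \cite{HO03} showed that its solution is not the stadium proposed by B.A.~Troesch \cite{T73}. J.~Lamboley \cite{L11} proved, under an a priori assumption on the structure of the boundary, that the solution is $C^{1,1/2}$ and no better.

When the functional contains the perimeter, minimizers are $C^{1,1}$. This was proved in the plane by J.~Lamboley, A.~Novruzov and M.~Pierre \cite{LNP12}, and in all dimensions by J.~Lamboley and R.~Prunier \cite{LP23}. These arguments rest on the coercivity of the perimeter and do not apply to \eqref{model}. The optimal regularity in \eqref{model} has remained open, with $C^{1,1/2}$ as the natural candidate; see the discussions in \cite{LP17} and \cite{LP23}. For $n\geqslant3$ we know of no earlier result beyond $C^1$.

We determine the optimal regularity for $n\geqslant 3$. In its simplest form, our result reads as follows.
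\vspace{0.1cm}

\noindent\textit{For all $n\geqslant2$, all $k$ and every box $D$, the unit normal of a minimizer of \eqref{model} satisfies}
\begin{equation}\label{log}
|\nu(x)-\nu(y)|\leqslant\frac{C}{\log(1/|x-y|)},\qquad x,y\in\partial K,\quad 0<|x-y|\leqslant\tfrac12 .
\end{equation}
\textit{For $n\geqslant3$ and $k=1$ there are a bounded $C^\infty$ box $D$ and $\Lambda>0$ such that no minimizer has a better modulus near a certain point of $\partial K\cap D$.}
\vspace{0.1cm}

We also characterize the convex sets that solve \eqref{model} for some $k$, $\Lambda$ and $D$. They are exactly those for which the Dini integral of the normal is bounded uniformly in the base point.

The main idea comes from the work of D.E.~Apushkinskaya and A.I.~Nazarov \cite{AN16} on the failure of the Hopf--Oleinik lemma. They observed that if a convex boundary leaves its supporting plane by $r\delta(r)$ at a single point at distance $r$, then the oscillation of $u/x_n$ drops by a factor $1-\varkappa\delta(r)$ on that scale. The normal derivative therefore vanishes unless $\delta$ satisfies the Dini condition. We use this as a regularity mechanism. Optimality prevents the slope from becoming small at exposed points, so the product of these factors is bounded below. Convexity then carries the resulting bound to all other boundary points.

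Two further tools are borrowed. Testing optimality by cutting off caps is standard (see \cite{B03}, \cite{LP23}), and the comparison of eigenvalues with the torsion is taken from \cite{B12}.

One question is left undecided. For $D=\R^n$ estimate \eqref{log} holds, but our example uses a box, and the minimizers in the whole space might be smoother. The example shows that such an improvement cannot follow from minimality under localized convex perturbations alone.

\subsection{Notation and Conventions}

We work in $\R^n$, $n\geqslant2$, with the following notation.

\noindent $B_r(x)$ is the open ball, $B_r=B_r(0)$ and $B_r^+=B_r\cap\{x_n>0\}$;

\noindent a \emph{body} is a nonempty bounded open convex set;

\noindent $\K(a,b)$ is the class of bodies $K$ with $B_a\subset K\subset B_b$;

\noindent $\gamma_K(x)=\inf\{t>0:x\in tK\}$ is the gauge of $K\in\K(a,b)$;

\noindent $h_K$ is the support function and $\nu$ is the outer unit normal;

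\noindent $u_K>0$ is the first Dirichlet eigenfunction, with $\|u_K\|_{L^2}=1$;

\noindent $w_K\in H^1_0(K)$ solves $-\Delta w_K=1$, and $T(K)=\int_Kw_K$;

\noindent $E_f(K)=\min\{\int_K(\frac12|\nabla v|^2-fv):v\in H^1_0(K)\}$;

\noindent for $K\in\K(a,b)$, the function $v_K$ equals $1$ on $\overline B_{a/2}$, is harmonic in $K\setminus\overline B_{a/2}$ and vanishes on $\partial K$.

\medskip
\noindent The functions $u_K,w_K,v_K$ are extended by zero outside $K$. The letters $c,C,N$ denote positive constants, whose dependence is shown in parentheses when it matters.

\begin{definition}
A functional on bodies is \emph{admissible} if it has the form
$$
\mathcal E(K)=\Phi\big(\lambda_1(K),\dots,\lambda_k(K),E_f(K)\big),
$$
where $f\in L^\infty(\R^n)$ and $\Phi$ is locally Lipschitz on $(0,\infty)^k\times\R$. We study the following extension of \eqref{model}:
\begin{equation}\label{problem}
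\min\{\mathcal E(K)+\Lambda|K|:\ K\subset D\ \text{is a body}\},\qquad\Lambda>0 .
\end{equation}
\end{definition}

\begin{definition}
A body $K$ is a \emph{convex subsolution} if there are $\mathfrak A,\tau>0$ such that
\begin{equation}\label{sub}
|K\setminus L|\leqslant\mathfrak A\,\big(T(K)-T(L)\big)
\end{equation}
for all bodies $L\subset K$ with $T(K)-T(L)\leqslant\tau$.
\end{definition}

\begin{definition}
For a body with $C^1$ boundary and $x\in\partial K$ put
$$
\omega(x,r)=\max\{|\nu(y)-\nu(x)|:\ y\in\partial K,\ |y-x|\leqslant r\}.
$$
A body is \emph{uniformly Dini} if its boundary is $C^1$ and
$$
\sup_{x\in\partial K}\int_0^1\frac{\omega(x,r)}{r}\,dr<\infty .
$$
\end{definition}

\begin{remark}\label{rem-log}
Since $\omega(x,\cdot)$ is nondecreasing, $\omega(x,r)\log(1/r)\leqslant\int_r^1\omega(x,s)\frac{ds}{s}$. Thus a uniformly Dini body satisfies \eqref{log}. The supremum stands outside the integral, so the condition is weaker than the usual $C^{1,\mathrm{Dini}}$ regularity.
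\end{remark}

\section{Preliminaries}

\subsection{Properties of convex bodies}

Let $K\in\K(a,b)$ and $\gamma=\gamma_K$. The function $\gamma$ is convex and $1/a$-Lipschitz. The supporting hyperplanes at $x\in\partial K$ are the sets $\{y:p\cdot y=1\}$ with $p$ in the subdifferential $\partial\gamma(x)$. Such a vector satisfies $1/b\leqslant|p|\leqslant1/a$ and $p\cdot y\leqslant\gamma(y)$ for all $y$.

For $x\in\partial K$ we set
$$
\delta(x,r)=\frac1r\max_{|y|\leqslant r}\big(\gamma(x+y)+\gamma(x-y)-2\big),\qquad
\J(x)=\int_0^a\frac{\delta(x,r)}{r}\,dr .
$$
By convexity $\delta(x,\cdot)$ is nondecreasing, and $0\leqslant\delta\leqslant2/a$.

\begin{lemma}\label{geometry}
Let $x\in\partial K$ and $p\in\partial\gamma(x)$.
\begin{itemize}
\item[(a)] For $0<\rho\leqslant b$ there is $z\in\partial K$ with $|z-x|\leqslant\rho$ whose distance from $\{p\cdot y=1\}$ is at least $\frac{a^2}{12b}\,\rho\,\delta\big(x,\frac{a\rho}{4b}\big)$.
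\item[(b)] If $\partial K$ is $C^1$ and $r\leqslant a/2$, then $\delta(x,r)\leqslant C(a,b)\big(\omega(x,4br/a)+r\big)$.
\item[(c)] $K$ is uniformly Dini if and only if $\J$ is bounded on $\partial K$.
\item[(d)] The supremum of $\J$ over $\partial K$ equals its supremum over the exposed points of $\overline K$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\phi(y)=\gamma(y)-p\cdot y$. Then $\phi\geqslant0$, $\phi(x)=0$, and
\begin{equation}\label{phi}
\tfrac12r\delta(x,r)\leqslant\max_{|y|\leqslant r}\phi(x+y)\leqslant r\delta(x,r).
\end{equation}
If $|y|\leqslant r\leqslant a/2$, then $|\gamma(x+y)-1|\leqslant r/a\leqslant\frac12$. Hence the point $z(y)=(x+y)/\gamma(x+y)\in\partial K$ satisfies $|z(y)-x|\leqslant4br/a$.

(a) Take $r=\frac{a\rho}{4b}$ and let $y$ realize the maximum in \eqref{phi}. The distance from $z(y)$ to the hyperplane is
$$
\frac{\phi(x+y)}{\gamma(x+y)\,|p|}\geqslant\frac{a}{3}\,r\,\delta(x,r).
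$$

(b) By convexity,
$$
\gamma(x+y)+\gamma(x-y)-2\leqslant|y|\,|\nabla\gamma(x+y)-\nabla\gamma(x-y)|.
$$
It remains to note that $\nabla\gamma(x\pm y)=\nu(z)/(\nu(z)\cdot z)$ with $z=z(\pm y)$, and that $\nu(z)\cdot z\geqslant a$.

(c) One implication follows from (b). For the other, let $|y-x|\leqslant r$ and $q\in\partial\gamma(y)$. Then $q-p\in\partial\phi(y)$, so $\phi$ is at least $r|q-p|$ somewhere in $\overline B_r(y)$. By \eqref{phi}, $|q-p|\leqslant2\delta(x,2r)$. If $\J$ is bounded, then $\delta(x,r)\to0$ as $r\to0$. Hence $\gamma$ is $C^1$ away from the origin, and $\omega(x,r)\leqslant4b\,\delta(x,2r)$.

(d) The function $\delta(\cdot,r)$ is continuous, so $\J$ is lower semicontinuous by Fatou's lemma. By Straszewicz's theorem every extreme point is a limit of exposed points. Thus a bound for $\J$ at exposed points holds at all extreme points. By Minkowski's theorem any $x\in\partial K$ is a convex combination $\sum t_ix^i$ of extreme points (for both theorems see \cite[\S1.4]{S14}). Convexity of $\gamma$ gives $\delta(x,r)\leqslant\sum t_i\delta(x^i,r)$, and so $\J(x)\leqslant\sum t_i\J(x^i)$.
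\end{proof}

\subsection{Properties of the functionals}

The first lemma follows \cite{B12}.

\begin{lemma}\label{minimizer-sub}
Every minimizer of \eqref{problem} is a convex subsolution.
\end{lemma}

\begin{proof}
Let $K$ be a minimizer and $L\subset K$ a body. Let $R_K,R_L$ be the Green operators, acting in $L^2(K)$. The kernel of $R_K-R_L$ is nonnegative and has integral $\theta=T(K)-T(L)$. Therefore
\begin{equation}\label{green}
|\langle(R_K-R_L)g,g\rangle|\leqslant\|g\|_\infty^2\,\theta .
\end{equation}
With $g=f$ this gives $|E_f(L)-E_f(K)|\leqslant\frac12\|f\|_\infty^2\theta$.

Now let $j\leqslant k$ and apply \eqref{green} to unit vectors $g$ in the span of the first $j$ eigenfunctions of $K$, which are bounded. The max-min principle yields
$$
\lambda_j(K)^{-1}\geqslant\lambda_j(L)^{-1}\geqslant\lambda_j(K)^{-1}-C(K,k)\,\theta .
$$
For small $\theta$ we obtain $\Lambda|K\setminus L|\leqslant\mathcal E(L)-\mathcal E(K)\leqslant C\theta$.
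\end{proof}

We shall use two standard bounds for $K\in\K(a,b)$:
\begin{gather}
|\nabla u_K|\leqslant C(n,a,b),\label{lip}\\
u_K(x),\ v_K(x)\geqslant c(n,a,b,d)\quad\text{if}\quad B_d(x)\subset K .\label{harnack}
\end{gather}
For \eqref{lip}, note that $\lambda_1(K)$ and $\sup u_K$ are bounded. Comparison with a slab gives $u_K\leqslant Cw_K\leqslant C\operatorname{dist}(\cdot,\partial K)$, and interior estimates finish the argument. Estimate \eqref{harnack} follows from the Harnack inequality.

We also need D.~Jerison's variational formula \cite[\S7]{J96} (see also \cite{C05}). For any bodies $K$ and $Q$,
\begin{equation}\label{jerison}
\frac{d}{ds}\lambda_1(K+sQ)\Big|_{s=0+}=-\int_{\partial K}h_Q(\nu)\,|\nabla u_K|^2\,d\mathcal H^{n-1}.
\end{equation}
Here $\nabla u_K$ is the nontangential limit, which exists almost everywhere on $\partial K$.

\begin{lemma}\label{path}
Let $L\subset L'$ belong to $\K(a,b)$. Put $L_t=(1-t)L+tL'$, $V(t)=|L_t|$ and $\eta=h_{L'}-h_L\geqslant0$. Then $V'(t)=\int_{\partial L_t}\eta(\nu)\,d\mathcal H^{n-1}$ and
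\begin{equation}\label{hadamard}
\lambda_1(L)-\lambda_1(L')=\int_0^1\!\!\int_{\partial L_t}\eta(\nu)\,|\nabla u_{L_t}|^2\,d\mathcal H^{n-1}dt\leqslant C(n,a,b)\,|L'\setminus L| .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $V'$ is classical \cite[\S5.1]{S14}. Since $L_t\subset L_{t+s}\subset(1+sb/a)L_t$, the function $t\mapsto\lambda_1(L_t)$ is Lipschitz. We have
$$
L_{t+s}=\frac{1-t-s}{1-t}\Big(L_t+\frac{s}{1-t-s}L'\Big).
$$
By scaling and \eqref{jerison}, the right derivative of $\lambda_1(L_t)$ equals
$$
\frac1{1-t}\Big(2\lambda_1(L_t)-\int_{\partial L_t}h_{L'}(\nu)|\nabla u_{L_t}|^2\Big).
$$
Formula \eqref{jerison} with $Q=K=L_t$ gives $2\lambda_1(L_t)=\int_{\partial L_t}h_{L_t}(\nu)|\nabla u_{L_t}|^2$. As $h_{L'}-h_{L_t}=(1-t)\eta$, the equality in \eqref{hadamard} follows. The inequality follows from \eqref{lip}.
\end{proof}

\section{Slope estimates near the boundary}

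In the first two lemmas $K$ is a body with $0\in\partial K$ and $K\subset\{x_n>0\}$. We put
$$
U=w_K+\frac{x_n^2}{2},\qquad M(r)=\sup_{B_r^+}\frac{U}{x_n}.
$$
The function $U$ is continuous and harmonic in $K$. It lies above $x_n^2/2$, with equality outside $K$. Hence it is subharmonic in $\R^n$. Comparison with a slab gives
\begin{equation}\label{M-bounds}
\frac r2\leqslant M(r)\leqslant\frac d2\qquad\text{if}\quad r\leqslant d\quad\text{and}\quad\operatorname{diam}K\leqslant d .
\end{equation}

The following lemma is the form of \cite[Theorem~4.1]{AN16} that we need. We give the proof, since we have a right-hand side and need constants independent of the boundary point.

\begin{lemma}\label{decay}
Suppose that $M(4r)\geqslant r$, and let $y\notin K$ satisfy $|y|\leqslant r$ and $y_n\geqslant0$. Then
$$
M(r/2)\leqslant\Big(1-\varkappa\,\frac{y_n}{r}\Big)M(4r),\qquad\varkappa=\varkappa(n)\in(0,1).
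$$
\end{lemma}

\begin{proof}
We may assume $y_n>0$. Write $M=M(4r)$. The function $v=Mx_n-U$ is nonnegative and superharmonic in $B_{4r}^+$.

The slice $K\cap\{x_n=y_n\}$ is convex and does not contain $y$. So it misses an $(n-1)$-dimensional half-ball $\Sigma\subset\{x_n=y_n\}$ with center $y$ and radius $r$. On $\Sigma$ we have $v=y_n(M-y_n/2)\geqslant My_n/2$.

Compare $v$ with the harmonic measure of $\Sigma$ in $B_{2r}(y)\cap\{x_n>y_n\}$. This gives
$$
v\geqslant c(n)My_n\quad\text{on}\quad B:=\overline B_{r/4}(y+re_n).
$$
The ball $B$ lies in $\overline B_{9r/4}\cap\{x_n\geqslant3r/4\}$. Consider the harmonic function in $B_{4r}^+\setminus B$ equal to $1$ on $\partial B$ and to $0$ on $\partial B^+_{4r}$. By the Harnack inequality and the Hopf barrier it is at least $c(n)x_n/r$ in $B^+_{r/2}$. Thus $v\geqslant\varkappa M(y_n/r)\,x_n$ in $B_{r/2}^+$.
\end{proof}

\begin{lemma}\label{cut}
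Suppose that $\overline K\cap\{x_n=0\}=\{0\}$, and put $K_h=K\cap\{x_n>h\}$. For every $r>0$ and all sufficiently small $h>0$,
$$
T(K)-T(K_h)\leqslant N_1(n)\,M(r)^2\,|K\setminus K_h| .
$$
\end{lemma}

\begin{proof}
Write $M=M(r)$, $w=w_K$, $w_h=w_{K_h}$ and $S=K\cap\{x_n=h\}$. Take $h\leqslant r$ so small that $K_h\neq\varnothing$ and $K\setminus K_h\subset B_{r/4}$. Both $w$ and $w_h$ belong to $H^2(K_h)$ by convexity \cite[Theorem~3.2.1.2]{G85}. Green's formula gives
\begin{equation}\label{cut-green}
T(K)-T(K_h)=\int_{K\setminus K_h}w\,dx+\int_Sw\,\partial_nw_h\,d\mathcal H^{n-1}.
\end{equation}
On $K\setminus K_h$, which contains $S$, we have $w\leqslant Mh$.

The function $w_h+(x_n-h)^2/2$ is subharmonic and vanishes for $x_n=h$. In $B_r\cap\{x_n>h\}$ it is at most $U\leqslant Mr$. Comparison in half-balls of radius $r/2$ centered on $S$ gives $\partial_nw_h\leqslant C(n)M$ on $S$.

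Finally, $\overline{K\setminus K_h}$ contains the cone over $S$ with vertex $0$, so $h\,\mathcal H^{n-1}(S)\leqslant n|K\setminus K_h|$. Substituting in \eqref{cut-green} and using $h\leqslant r\leqslant2M$, we obtain the claim.
\end{proof}

Next we bound the slope from below. Estimates of this kind go back to \cite{W67}; see also \cite{S08} and \cite{TL24}.

\begin{lemma}\label{hopf}
There are $\psi_0(n),N_2(n)>0$ with the following property. Let $K\in\K(a,b)$, $x\in\overline K$, $|\n|=1$, and let $\psi:(0,2\ell]\to[0,\psi_0]$ be nondecreasing. Suppose that
$$
x+y\in K\quad\text{whenever}\quad0<|y|<2\ell\quad\text{and}\quad y\cdot\n>|y|\,\psi(|y|).
$$
Then
$$
v_K(x+s\n)\geqslant c(n,a,b,\ell)\,s\,\exp\Big(-N_2\int_s^{2\ell}\frac{\psi(r)}{r}\,dr\Big),\qquad0<s\leqslant\ell .
$$
\end{lemma}

\begin{proof}
Let $v(y)=v_K(x+y)$, and choose coordinates with $\n=e_n$. Let $H$ be the harmonic measure in $B_1^+$ of the spherical part of the boundary. Fix $N=N(n)\geqslant2$ such that $H\leqslant Ny_n$ in $B_{1/2}^+$, and put $\psi_0=1/(8N)$. Define
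$$
r_j=2^{-j}\ell,\qquad\kappa_0=4\psi_0,\qquad\kappa_{j+1}=4\psi(r_j),\qquad m_{j+1}=(1-N\kappa_j)\,m_j ,
$$
so that $N\kappa_j\leqslant\frac12$. We claim that, for a suitable $m_0=m_0(n,a,b,\ell)>0$,
\begin{equation}\label{induction}
v\geqslant m_j(y_n-\kappa_jr_j)\quad\text{in}\quad\overline B_{r_j},\qquad j\geqslant0 .
\end{equation}
If $|y|\leqslant\ell$ and $y_n>4\psi_0\ell$, then $B_{\psi_0\ell}(x+y)\subset K$. So the case $j=0$ follows from \eqref{harnack}.

Assume \eqref{induction} for some $j$. In $B_{r_j}\cap\{y_n>r_j\psi(r_j)\}$ the function $v$ is superharmonic, and the maximum principle gives
$$
v\geqslant m_j\big(y_n-r_j\psi(r_j)-\kappa_jr_jH(y/r_j)\big).
$$
Consequently, in $\overline B_{r_{j+1}}$,
$$
v\geqslant m_j\big((1-N\kappa_j)y_n-r_j\psi(r_j)\big)\geqslant m_{j+1}\big(y_n-2r_j\psi(r_j)\big);
$$
the first inequality is trivial where $y_n\leqslant r_j\psi(r_j)$. This is \eqref{induction} for $j+1$.

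For $r_{j+1}<s\leqslant r_j$ we obtain $v(se_n)\geqslant m_js/2$. It remains to note that
$$
m_j\geqslant\frac{m_0}{2}\exp\Big(-8N\sum_{i\leqslant j-2}\psi(r_i)\Big),\qquad
\psi(r_i)\log2\leqslant\int_{r_i}^{2r_i}\frac{\psi(r)}{r}\,dr .\qedhere
$$
\end{proof}

The last lemma converts a lower bound for the slope into a gain in the eigenvalue. The bound is required only on the larger body, and only in the directions in which that body is strictly larger.

\begin{lemma}\label{push}
Let $L\subset L'$ belong to $\K(a,b)$. Suppose that
\begin{equation}\label{push-hyp}
\liminf_{s\to0+}\frac{v_{L'}(y-s\nu)}{s}\geqslant\mu>0
\end{equation}
for all $y\in\partial L'$ and all unit vectors $\nu$ with $y\cdot\nu=h_{L'}(\nu)>h_L(\nu)$. Then
$$
\lambda_1(L)-\lambda_1(L')\geqslant c(n,a,b)\,\mu^2\,|L'\setminus L| .
$$
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{path}. Let $\frac12\leqslant t<1$. Let $x\in\partial L_t$ be a point at which the normal $\nu$ and the nontangential limit of $\nabla u_{L_t}$ exist, and suppose $\eta(\nu)>0$. Write $x=(1-t)z+ty$ with $z\in\overline L$ and $y\in\overline{L'}$. Then $y\cdot\nu=h_{L'}(\nu)$, so \eqref{push-hyp} holds at $y$.

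Since $(1-t)z+tL'\subset L_t$, the function
$$
\xi\mapsto u_{L_t}\big((1-t)z+t\xi\big)
$$
is positive and superharmonic in $L'$. For $|\xi|\leqslant a/2$ its argument is at distance at least $a/4$ from $\partial L_t$. By \eqref{harnack} and the maximum principle, this function is at least $c\,v_{L'}(\xi)$ in $L'$. Taking $\xi=y-s\nu$ we get $|\nabla u_{L_t}(x)|\geqslant c\mu$.

Now \eqref{hadamard} gives
$$
\lambda_1(L)-\lambda_1(L')\geqslant c\mu^2\int_{1/2}^1V'(t)\,dt .
$$
The function $V'$ is a polynomial of degree less than $n$, nonnegative on $[0,1]$. All norms on such polynomials are equivalent, so $\int_{1/2}^1V'\geqslant c(n)\int_0^1V'=c(n)|L'\setminus L|$.
\end{proof}

\begin{remark}\label{rem-hull}
Suppose that $L'=\conv(L\cup A)$, where the body $A$ is a union of balls of radius $r$. If $y\cdot\nu=h_{L'}(\nu)>h_L(\nu)$, then $y\in\partial A$ and $B_r(y-r\nu)\subset A$. By the classical Hopf barrier, \eqref{push-hyp} therefore holds with $\mu=c(n)\mu_0$, provided that $v_{L'}\geqslant\mu_0r$ in $B_{r/2}(\xi)$ whenever $B_r(\xi)\subset A$.
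\end{remark}

\section{Main results}

\begin{thm}\label{characterization}
For a body $K\subset\R^n$, $n\geqslant2$, the following are equivalent.
\begin{itemize}
\item[(i)] $K$ solves \eqref{problem} for some admissible $\mathcal E$, some $\Lambda>0$ and some $D$.
\item[(ii)] $K$ is a convex subsolution.
\item[(iii)] $K$ is uniformly Dini.
\item[(iv)] For all small $\Lambda>0$, $K$ minimizes $\lambda_1+\Lambda|\cdot|$ among the bodies contained in $K$.
\end{itemize}
If $K\in\K(a,b)$ satisfies \eqref{sub}, then $\sup_{\partial K}\J\leqslant C(n,a,b,\mathfrak A)$.
\end{thm}

\begin{proof}
Lemma~\ref{minimizer-sub} gives (i)$\Rightarrow$(ii), and (iv)$\Rightarrow$(i) is trivial.

\smallskip
(ii)$\Rightarrow$(iii). After a translation, $K\in\K(a,b)$. Let $x$ be an exposed point of $\overline K$. Define $M(r)$ in coordinates centered at $x$ in which $K\subset\{x_n>0\}$ and $\overline K\cap\{x_n=0\}=\{0\}$. Lemma~\ref{cut} and \eqref{sub}, with $L=K_h$ and $h$ small, give
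\begin{equation}\label{nondeg}
M(r)\geqslant\mu:=(\mathfrak AN_1)^{-1/2}\qquad\text{for all }r>0 .
\end{equation}

Put $r_j=8^{-j}\min\{\mu,b/2\}$. Then $M(4r_j)\geqslant r_j$ and $4r_{j+1}=r_j/2$. We apply Lemma~\ref{decay} at the point given by Lemma~\ref{geometry}(a) with $\rho=r_j$:
$$
M(4r_{j+1})\leqslant(1-\varkappa_1\delta_j)\,M(4r_j),\qquad
\delta_j=\delta\Big(x,\frac{ar_j}{4b}\Big),\quad\varkappa_1=\frac{\varkappa a^2}{12b}.
$$
By \eqref{M-bounds}, $M(4r_0)\leqslant b$. Together with \eqref{nondeg} this yields
$$
\mu\leqslant b\prod_{j\geqslant0}(1-\varkappa_1\delta_j),\qquad\text{whence}\qquad
\sum_{j\geqslant0}\delta_j\leqslant\frac1{\varkappa_1}\log\frac b\mu .
$$
Since $\delta(x,\cdot)$ is nondecreasing and at most $2/a$,
$$
\J(x)\leqslant\frac{\log8}{\varkappa_1}\log\frac b\mu+\frac2a\log\frac{4b}{r_0}.
$$
This bound does not depend on the exposed point $x$. Parts (d) and (c) of Lemma~\ref{geometry} give (iii) and the last assertion of the theorem.

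\smallskip
(iii)$\Rightarrow$(iv). Choose the origin and $a,b$ so that $B_{2a}\subset K\subset B_b$. Let $x\in\partial K$ and $\n=-\nu(x)$. By \eqref{phi}, $x+y\in K$ whenever $y\cdot\n>b|y|\delta(x,|y|)$. By Lemma~\ref{geometry}(c), $\J$ is bounded, and $\delta(x,r)\leqslant\J(x)/\log(a/r)$ for $r<a$. So Lemma~\ref{hopf} applies with $\psi=b\,\delta(x,\cdot)$ and with $\ell$ independent of $x$. It shows that $v_K$ satisfies \eqref{push-hyp} at all boundary points with a common $\mu>0$. By Lemma~\ref{push},
\begin{equation}\label{gain}
\lambda_1(L)-\lambda_1(K)\geqslant c(K)\,|K\setminus L|
\end{equation}
for all bodies $L$ with $B_a\subset L\subset K$.

A body $L\subset K$ that does not contain $B_a$ lies in $K\cap\{y\cdot e<a\}$ for some unit vector $e$. This intersection contains $B_a$ and omits a fixed fraction of $B_{2a}$. Applying \eqref{gain} to it, we get $\lambda_1(L)-\lambda_1(K)\geqslant c$. So \eqref{gain} holds for all $L\subset K$ with a smaller constant, which proves (iv).
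\end{proof}

In (iv) the box is as rough as the minimizer. We now show that a smooth box can produce the worst modulus at an interior point.

\begin{thm}\label{example}
Let $n\geqslant3$. There are a bounded $C^\infty$ domain $D$, a point $x^0\in D$ and $\Lambda>0$ with the following property. Problem \eqref{model} with $k=1$ has solutions, every solution $K$ has $x^0\in\partial K$, and for every neighborhood $\mathcal N$ of $x^0$
\begin{equation}\label{lower}
\liminf_{s\to0}\ \log\frac1s\ \sup_{x\in\partial K\cap\mathcal N}\omega(x,s)>0 .
\end{equation}
\end{thm}

\begin{proof}
The proof has four steps. We construct a body $P$ with a ridge whose angle tends to zero at $x^0$, and a smooth box containing this ridge in its interior. We then show that a minimizer stays inside $P$ but comes exponentially close to the ridge.

Write $x=(x_1,x')$ with $x'\in\R^{n-1}$, fix a unit vector $e\in\R^{n-1}$, and put $x^0=(0,e)$. In this proof $a=\frac14$ and $b=3$. Constants depend only on $n$ and on the function $R$ fixed below.

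\paragraph{$\boxed{1.}$} \emph{The box.}
Fix a concave function $R$ on $[0,\frac34]$ that is smooth and positive on $[0,\frac34)$, equals $1-s$ on $[0,\frac12]$, and equals $2\sqrt{3/4-s}$ near $\frac34$. Since $R'\leqslant-1$, the function $|x'-se|-R(s)$ is convex in $(s,x')$ and nondecreasing in $s$. Hence
$$
P=\big\{x:\ |x_1|<\tfrac34,\ \big|x'-|x_1|e\big|<R(|x_1|)\big\}
$$
is a body. Its boundary is smooth except on the ridge $\{(0,\theta):|\theta|=1\}$. Put
$$
\gamma_0(x)=\big|x'-|x_1|e\big|+|x_1| .
$$
Then $P\subset\{\gamma_0<1\}$, and the two sets coincide for $|x_1|\leqslant\frac12$. Also $B_{1/3}\subset P\subset B_2$.

Let $0<\rho\leqslant\frac18$. Choose smooth functions $\sigma$ and $\beta$ on $\R$ such that $0\leqslant\sigma(s)\leqslant|s|$, $0\leqslant\beta\leqslant1$ and $\beta(0)>0$, while $\sigma(s)=|s|$ and $\beta(s)=0$ for $|s|\geqslant\rho$. Set
$$
D=\big\{x:\ |x_1|<\tfrac34,\ |x'-\sigma(x_1)e|<R(\sigma(x_1))+\beta(x_1)\big\}.
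$$
This is a $C^\infty$ domain with $P\subset D\subset B_3$ and $x^0\in D$. It coincides with $P$ for $|x_1|\geqslant\rho$.

Minimizers of $\mathcal F=\lambda_1+\Lambda|\cdot|$ among the bodies in $D$ exist. This follows from the Blaschke selection theorem, since $\lambda_1$ is continuous under Hausdorff convergence of bodies and tends to infinity when they degenerate.

Consider minimizers along a sequence $(\rho,\Lambda)\to0$. Any limit body is contained in $P$, and its first eigenvalue is at most $\lambda_1(P)$. So it equals $P$. Hence for small $\rho$ and $\Lambda$ every minimizer belongs to $\K(\frac14,3)$. From now on $K$ denotes such a minimizer.

\paragraph{$\boxed{2.}$} \emph{The minimizer stays in $P$.}
Let $A$ be the union of all balls of radius $r_0$ contained in $P$. We fix $r_0\leqslant\frac18$ so small that $\overline A$ contains the set $\partial P\cap\{\frac14\leqslant|x_1|\leqslant\frac12\}$, near which $\partial P$ is smooth. The set $A$ is a body containing the origin. We claim that, for small $\rho$ and $\Lambda$,
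\begin{equation}\label{trapped}
A\subset K\subset P .
\end{equation}

We parametrize the conical parts of $\partial P$ by
$$
X_\pm(s,\theta)=\big(\pm s,\ se+(1-s)\theta\big),\qquad0\leqslant s\leqslant\tfrac12,\quad\theta\in S^{n-2}.
$$
In the coordinates $x=\tau X_\pm(s,\theta)$ the volume element is $\tau^{n-1}(1-s)^{n-2}\,d\tau\,ds\,d\theta$. Put $g_\pm=\gamma_K(X_\pm)-1$. Then $\frac19\leqslant1+g_\pm\leqslant8$, and $\tau X_\pm\in K$ exactly when $\tau<1/(1+g_\pm)$.

A point of $K\setminus P$ has $|x_1|<\rho$, so it has coordinates $\tau\geqslant1$ and $s<\rho$. For $s\geqslant\rho$ we have $X_\pm\notin D$, and therefore $g_\pm\geqslant0$. For $\frac14\leqslant s\leqslant\frac12$ and $\tau<1$ we have $\tau X_\pm\in A$. It follows that
\begin{align*}
|K\setminus P|&\leqslant C\sum_\pm\int_{S^{n-2}}\int_0^\rho\max\{-g_\pm,0\}\,ds\,d\theta,\\
|A\setminus K|&\geqslant c\sum_\pm\int_{S^{n-2}}\int_{1/4}^{1/2}g_\pm\,ds\,d\theta .
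\end{align*}
The map $X_\pm$ is affine in $s$, so $g_\pm$ is convex in $s$. Since $g_\pm(\rho,\theta)\geqslant0$, for $s<\rho$ and $\frac14\leqslant s'\leqslant\frac12$ we get
$$
-g_\pm(s,\theta)\leqslant\frac{\rho-s}{s'-\rho}\,g_\pm(s',\theta)\leqslant8\rho\,g_\pm(s',\theta).
$$
Consequently
\begin{equation}\label{lever}
|K\setminus P|\leqslant C\rho^2\,|A\setminus K| .
\end{equation}

Now let $L=K\cap P$ and $L'=\conv(L\cup A)\subset P$. Note that $A\setminus K\subset L'\setminus L$. By \eqref{hadamard} and \eqref{lever},
$$
\lambda_1(L)-\lambda_1(K)\leqslant C|K\setminus P|\leqslant C\rho^2|L'\setminus L| .
$$
By \eqref{harnack}, Remark~\ref{rem-hull} and Lemma~\ref{push},
$$
\lambda_1(L)-\lambda_1(L')\geqslant c_1|L'\setminus L| .
$$
Since $K$ is a minimizer,
$$
0\leqslant\mathcal F(L')-\mathcal F(K)\leqslant(C\rho^2+\Lambda-c_1)\,|L'\setminus L| .
$$
The constants do not depend on $\rho$ or $\Lambda$. For small $\rho$ and $\Lambda$ we conclude that $|L'\setminus L|=0$, and then $|K\setminus P|=0$ by \eqref{lever}. This proves \eqref{trapped}. We now fix $\rho$.

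\paragraph{$\boxed{3.}$} \emph{The minimizer approaches the ridge.}
Since $n\geqslant3$, for every small $m>0$ there is $\theta\in S^{n-2}$ with $\theta\cdot e=1-m$. Put
$$
q=(0,\theta),\qquad\n=-q,\qquad\ep=\exp(-1/m),\qquad\bar x=q+2\ep\n .
$$
We claim that, if $\Lambda$ is small enough, then
\begin{equation}\label{close}
\bar x\in K\qquad\text{for all small }m .
\end{equation}

For a vector $y$ write $t=y\cdot\n$. Apply the inequalities
$$
1+\theta\cdot\zeta\leqslant|\theta+\zeta|\leqslant1+\theta\cdot\zeta+\tfrac12|\zeta|^2
$$
to $\zeta=y'-|y_1|e$. They give
\begin{equation}\label{wedge}
1-t+m|y_1|\leqslant\gamma_0(q+y)\leqslant1-t+m|y_1|+|y|^2 .
\end{equation}
If $t>|y|^2$, then $|y_1|<\frac12$. Hence
\begin{equation}\label{inside}
q+y\in P\qquad\text{whenever}\quad t>m|y|+|y|^2 .
\end{equation}
In particular, $B_\ep(\bar x)\subset P$ for small $m$.

Let $d=m^2/(16r_0)$; for small $m$ we have $2\ep\leqslant d\leqslant r_0$. Consider the ball $B=B_{r_0}(q+(r_0+d)\n)$. If $q+y\in B$, then $2(r_0+d)t>|y|^2+2r_0d$. As $r_0+d\leqslant\frac14$, this implies
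$$
t>2|y|^2+\tfrac14m^2\geqslant m|y|+|y|^2 .
$$
By \eqref{inside}, $B\subset P$. By \eqref{trapped}, $B\subset A\subset K$.

Put $L'=\conv(K\cup B_\ep(\bar x))\subset P$. We check that
\begin{equation}\label{cone}
\bar x+y\in L'\qquad\text{whenever}\quad2r_0t>m|y|+|y|^2 .
\end{equation}
The center of $B$ is $\bar x+l\n$, where $l\geqslant r_0$ and $l^2-r_0^2\leqslant3r_0d\leqslant\frac14m^2$. So $\bar x+y\in B$ as soon as $2r_0t>|y|^2+\frac14m^2$. This proves \eqref{cone} for $|y|\geqslant m/4$. If $|y|<m/4$, the same criterion shows that $\bar x+\frac{m}{2|y|}y\in B$, and \eqref{cone} follows by convexity.

By \eqref{cone}, Lemma~\ref{hopf} applies to $L'$ at $\bar x$, with $\psi(r)=(m+r)/(2r_0)$ and $\ell=r_0\psi_0/2$, once $m\leqslant r_0\psi_0$. Since $m\log(1/\ep)=1$, the integral $\int_{\ep/2}^{2\ell}\psi(r)\frac{dr}r$ is bounded independently of $m$. Hence $v_{L'}(\bar x+\frac\ep2\n)\geqslant c\,\ep$. The function $v_{L'}$ is positive and harmonic in $B_\ep(\bar x)$, so the Harnack inequality gives $v_{L'}\geqslant c\,\ep$ in $B_{\ep/2}(\bar x)$.

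Remark~\ref{rem-hull} and Lemma~\ref{push} now yield
$$
\lambda_1(K)-\lambda_1(L')\geqslant c_2|L'\setminus K|,
$$
where $c_2$ does not depend on $m$ or $\Lambda$. We fix $\Lambda<c_2$, small enough for the previous steps as well. Minimality forces $L'=K$, which proves \eqref{close}.

\paragraph{$\boxed{4.}$} \emph{The oscillation of the normal.}
We have $\bar x\in K$ and $q\notin K$. So there is a point $x=q+t_0\n\in\partial K$ with $0\leqslant t_0\leqslant2\ep$. As $m\to0$ these points tend to $x^0$, whence $x^0\in\partial K$.

By \eqref{trapped}, $\gamma_K\geqslant\gamma_0$. With $r=4\ep/m$, the left inequality in \eqref{wedge} gives
$$
\gamma_K(x+re_1)+\gamma_K(x-re_1)-2\geqslant2mr-4\ep=mr .
$$
Thus $\delta(x,r)\geqslant m$. The boundary of $K$ is $C^1$ by Theorem~\ref{characterization}, and Lemma~\ref{geometry}(b) gives
$$
m\leqslant C\big(\omega(x,48r)+r\big).
$$
Put $s=\exp(-1/(2m))$. For small $m$ we have $Cr\leqslant m/2$ and $48r\leqslant s$. Therefore
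$$
\omega(x,s)\geqslant cm=\frac{c}{2\log(1/s)} .
$$
Every small $s$ arises in this way, and \eqref{lower} follows.
\end{proof}

\begin{thm}[\textbf{Main Theorem}]
\leavevmode
\begin{itemize}
\item[(a)] Let $n\geqslant2$. Every minimizer of \eqref{problem} is uniformly Dini and satisfies \eqref{log}. The same holds for every minimizer of $\lambda_k$ among the bodies of given volume in $\R^n$.
\item[(b)] Let $n\geqslant3$. The modulus in \eqref{log} cannot be replaced by any modulus of order $o(1/\log(1/r))$, even locally on $\partial K\cap D$, for $\mathcal E=\lambda_1$ and a bounded $C^\infty$ box. In particular, the free boundary need not be $C^{1,\alpha}$ for any $\alpha>0$, nor $C^{1,\mathrm{Dini}}$. The same failure occurs when $\lambda_1$ is minimized among the bodies in $D$ of a suitable given volume.
\end{itemize}
\end{thm}

\begin{proof}
The first assertion of (a) follows from Theorem~\ref{characterization} and Remark~\ref{rem-log}. Let $K$ minimize $\lambda_k$ among the bodies of volume $|K|$. By scaling,
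$$
\lambda_k(L)\geqslant\lambda_k(K)\big(|K|/|L|\big)^{2/n}
$$
for every body $L$. Hence $K$ solves \eqref{model} with $D=\R^n$ and $\Lambda=2\lambda_k(K)/(n|K|)$.

For (b), take $D$, $\Lambda$ and a minimizer $K$ from Theorem~\ref{example}. Inequality \eqref{lower} excludes every modulus of order $o(1/\log(1/r))$ near $x^0$, and hence every Dini modulus. Finally, $K$ minimizes $\lambda_1$ among the bodies in $D$ of volume $|K|$. Any other solution of this constrained problem has the same value of $\lambda_1+\Lambda|\cdot|$, so it also satisfies \eqref{lower}.
\end{proof}

\begin{thebibliography}{LNP12}

\bibitem[AC81]{AC81}
H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

\bibitem[AN16]{AN16}
D.~E. Apushkinskaya and A.~I. Nazarov, \emph{A counterexample to the Hopf--Oleinik lemma (elliptic case)}, Anal. PDE \textbf{9} (2016), 439--458.

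\bibitem[BL09]{BL09}
T.~Brian\c{c}on and J.~Lamboley, \emph{Regularity of the optimal shape for the first eigenvalue of the Laplacian with volume and inclusion constraints}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 1149--1163.

\bibitem[Buc03]{B03}
D.~Bucur, \emph{Regularity of optimal convex shapes}, J. Convex Anal. \textbf{10} (2003), 501--516.

\bibitem[Buc12]{B12}
D.~Bucur, \emph{Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 1073--1083.

\bibitem[Col05]{C05}
A.~Colesanti, \emph{Brunn--Minkowski inequalities for variational functionals and related problems}, Adv. Math. \textbf{194} (2005), 105--140.

\bibitem[Gri85]{G85}
P.~Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, Boston, 1985.

\bibitem[HO03]{HO03}
A.~Henrot and E.~Oudet, \emph{Minimizing the second eigenvalue of the Laplace operator with Dirichlet boundary conditions}, Arch. Ration. Mech. Anal. \textbf{169} (2003), 73--87.

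\bibitem[Jer96]{J96}
D.~Jerison, \emph{The direct method in the calculus of variations for convex bodies}, Adv. Math. \textbf{122} (1996), 262--279.

\bibitem[KL19]{KL19}
D.~Kriventsov and F.~Lin, \emph{Regularity for shape optimizers: the degenerate case}, Comm. Pure Appl. Math. \textbf{72} (2019), 1678--1721.

\bibitem[Lam11]{L11}
J.~Lamboley, \emph{About H\"older-regularity of the convex shape minimizing $\lambda_2$}, Appl. Anal. \textbf{90} (2011), 263--278.

\bibitem[LNP12]{LNP12}
J.~Lamboley, A.~Novruzov, and M.~Pierre, \emph{Regularity and singularities of optimal convex shapes in the plane}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 311--343.

\bibitem[LP17]{LP17}
J.~Lamboley and M.~Pierre, \emph{Regularity of optimal spectral domains}, in: Shape optimization and spectral theory (A.~Henrot, ed.), De Gruyter Open, Warsaw, 2017.

\bibitem[LP23]{LP23}
J.~Lamboley and R.~Prunier, \emph{Regularity in shape optimization under convexity constraint}, arXiv preprint and journal version, 2022--2023.

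\bibitem[Saf08]{S08}
M.~V. Safonov, \emph{Boundary estimates for positive solutions to second order elliptic equations}, preprint, arXiv:0810.0522, 2008.

\bibitem[Sch14]{S14}
R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second expanded ed., Cambridge University Press, Cambridge, 2014.

\bibitem[TL24]{TL24}
C.~Torres-Latorre, \emph{Boundary estimates for non-divergence equations in $C^1$ domains}, preprint, 2024.

\bibitem[Tro73]{T73}
B.~A. Troesch, \emph{Elliptical membranes with smallest second eigenvalue}, Math. Comp. \textbf{27} (1973), 767--772.

\bibitem[Wid67]{W67}
K.-O. Widman, \emph{Inequalities for the Green function and boundary continuity of the gradient of solutions of elliptic differential equations}, Math. Scand. \textbf{21} (1967), 17--37.

\end{thebibliography}

\end{document}
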